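# Metric curvature of covers branched over reflection arrangements

Claude

*Autonomous unpublished manuscript*

MSC: 53C23 (20F36, 32S22, 52C35)

Keywords: branched cover, CAT(0) space, reflection arrangement, Dunkl connection

**Abstract**

Remove from $\mathbb C^n$ the mirrors of a finite unitary reflection group, pass to the universal cover, and complete the metric. We prove that the result is CAT(0). For Coxeter groups this was conjectured by Allcock, and it implies the conjecture of Charney and Davis that Deligne complexes are CAT(0). The proof works for every Dunkl arrangement. As a consequence, Allcock's theorem on covers of a nonpositively curved manifold branched over orthogonal submanifolds remains true when the submanifolds meet like the hyperplanes of any Dunkl arrangement.

## 1. Introduction

This paper concerns covers that branch infinitely over submanifolds meeting at angles other than right angles. Take a complete simply connected manifold of sectional curvature $\le\kappa\le0$, and remove a locally finite family of complete totally geodesic submanifolds of codimension 2. Allcock [2, theorem 5.1] proved that if these meet like the coordinate hyperplanes of $\mathbb C^n$, then the universal cover of what remains is contractible and its completion is CAT($\kappa$). In [3] he reduced the general problem to one about linear arrangements. He also conjectured that the completed universal cover of the complexified mirror complement of a finite Coxeter group is CAT(0).

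Our main result (theorem 6.1) proves this conjecture, and more: the completed universal cover of the complement of any *Dunkl arrangement* is CAT(0). These arrangements were introduced by Couwenberg, Heckman and Looijenga [13]. They include the mirrors of every finite unitary reflection group, all restrictions of such arrangements, and the braid arrangement with arbitrary positive masses. Theorem 7.1 is the resulting extension of Allcock's theorem. Some hypothesis on the angles is needed, since the conclusion fails for two non-orthogonal lines in $\mathbb C^2$.

Charney and Davis [11] treated three lines in $\mathbb C^2$, and Panov and Petrunin [23] treated all line arrangements there. As far as we know, the conjecture was open for every irreducible group of rank at least 3. For the braid arrangement, Panov and Petrunin [24] recently proved the weaker statement that there are no geodesic loops. The real points of the cover were known to form a CAT(0) space in types $A_3$ [10] and $B_3$ [15]. One consequence of the conjecture, the $K(\pi,1)$ conjecture for Artin groups, has been announced by OpenAI [21] with a different proof.

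The cover is a cone, so we must show that its link is CAT(1), and by induction we may assume this locally. The Euclidean metric belongs to a family of flat cone metrics $g_t$, $0\le t<1$, studied in [13], whose cone angles along the hyperplanes decrease with $t$. We identify the links of these cones so that their metrics *decrease* with $t$ and tend to 0. A loop shorter than $2\pi$ then stays short, and eventually it can be contracted through short loops. Bowditch's method [8] carries this conclusion back to $t=0$. Panov [22] combined Bowditch's method with a deformation of the metric on surfaces, and [24] proposes deforming the masses in a braid. Our identification of the links is an instance of Moser's trick [20]. The main new ingredient is inequality (5.1), which makes it distance non-increasing.

Section 3 contains the metric argument. Sections 4 and 5 construct the $g_t$ and prove the inequality, and section 6 proves the main theorem. A reader interested only in reflection groups needs just the definition from section 4.

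## 2. Background

We use the terminology of [9]. In particular, a CAT(1) space need only have geodesics between points at distance $<\pi$. For a connected Riemannian manifold $N$ we write $\widehat N$ for the metric completion of its universal cover. If $N=(0,\infty)\times S$ with metric $dr^2+r^2g_S$, then $\widehat N$ is the Euclidean cone over $\widehat S$. By Berestovskii's theorem [9, II.3.14] it is CAT(0) if and only if $\widehat S$ is CAT(1).

A loop $\gamma$ of length $<2\pi$ in a metric space $\Sigma$ is *majorized* if there are a compact convex set $D$ in an open hemisphere of the unit 2-sphere and a 1-Lipschitz map $D\to\Sigma$ carrying the boundary curve of $D$ to $\gamma$, preserving arclength. We allow $D$ to be a segment or a point. The next two theorems are proved in [1]. Neither requires local compactness.

**Theorem 2.1 (Reshetnyak).** *In a complete CAT(1) length space, every loop of length $<2\pi$ is majorized.* ∎

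**Theorem 2.2 (Lifting globalization).** *Let $\Sigma$ be a complete, locally CAT(1) length space and let $x\in\Sigma$. There are a complete CAT(1) length space $B$, a point $\tilde x\in B$ and a locally distance-preserving map $(B,\tilde x)\to(\Sigma,x)$ such that every path from $x$ of length $<\pi/2$ lifts uniquely to a path from $\tilde x$.* ∎

Now let $V$ be a complex inner product space of dimension $n$, let $\mathcal H$ be a finite set of linear hyperplanes, and let $M$ be the complement of their union. Hermitian forms are linear in the first variable. For $H\in\mathcal H$ let $\ell_H$ be a linear form with kernel $H$, and let $\pi_H$ be the orthogonal projection to $H^\perp$. A *flat* is an intersection of members of $\mathcal H$. Given weights $a_H>0$, put $R_H=a_H\pi_H$ and $R_L=\sum_{H\supseteq L}R_H$. We call $\mathcal H$ a *Dunkl arrangement* if the weights can be chosen so that
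$$[R_H,R_L]=0\quad\text{for every flat $L$ of codimension 2 and every }H\supset L.\tag{2.1}$$
This says that either $L$ lies in just two hyperplanes and they are orthogonal, or it lies in at least three and $R_L$ is scalar on $L^\perp$. By grouping the hyperplanes $K\ne H$ according to $K\cap H$, one sees that (2.1) then holds for flats of every codimension.

*Examples:* The mirrors of a finite unitary reflection group form a Dunkl arrangement with $a_H=1$, because a reflection in $H$ permutes the mirrors containing $L$. The hyperplanes $z_i=z_j$ form one for the metric $\sum m_i|z_i|^2$, with weights $m_i+m_j$. If $\mathcal H$ is Dunkl and $H\in\mathcal H$, then the restriction of $\mathcal H$ to $H$ is Dunkl, with operators $R_L|_H$.

Join two hyperplanes by an edge when their normals are not orthogonal. The normals in the components of this graph span orthogonal subspaces $V_1,\dots,V_k$. So $V=V_0\oplus V_1\oplus\dots\oplus V_k$ and $M=V_0\times M_1\times\dots\times M_k$, where $M_j$ is the complement of a Dunkl arrangement in $V_j$. We call $\mathcal H$ *irreducible* if $V=V_1$. Then the $R_H$ act irreducibly, so their sum is scalar. We always scale the weights of an irreducible arrangement so that $\sum R_H=1$.

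Suppose $\mathcal H$ is irreducible and $p\neq0$. The hyperplanes through $p$ form a Dunkl arrangement, and we call its decomposition $V_0\oplus\dots\oplus V_k$ the *decomposition at $p$*. The operator $R=\sum_{H\ni p}R_H$ vanishes on $V_0$ and is a scalar $\lambda_j>0$ on $V_j$. We have $\lambda_j<1$, since some hyperplane missing $p$ has a normal not orthogonal to $V_j$. In particular $a_H<1$ if $n\ge2$.

For irreducible $\mathcal H$ the *Dunkl connections* on $TM$ are
$$\nabla^t=d-tC,\qquad C=\sum_HR_H\frac{d\ell_H}{\ell_H}.$$
We write $C(u,v)$ for $C(u)v$. This is symmetric in $u$ and $v$, so $\nabla^t$ is torsion-free. It is flat by (2.1); see [13]. We write $z$ both for a point and for the radial vector field, and throughout the paper
$$\beta=1-t.$$
Since $C(z,v)=v$, we have $\nabla^t_vz=\beta v$. For real $t$, any $\nabla^t$-parallel Hermitian form satisfies
$$h_{\lambda z}(v,v)=|\lambda|^{-2t}h_z(v,v)\qquad(\lambda\in\mathbb C^*).\tag{2.2}$$
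The group $\pi_1(M)$ is generated by meridians of the hyperplanes. The holonomy around a meridian of $H$ is $1+2\pi i\,tR_H+O(t^2)$.

## 3. Collapsing metrics

In this section we show that the CAT(1) property can be detected by shrinking the metric. Call a space *uniformly locally CAT(1)* if for some $\varepsilon\in(0,\pi/2)$ all its open $\varepsilon$-balls are CAT(1).

**Theorem 3.1.** *Let $k_t$, $t_0\le t<1$, be Riemannian metrics on a connected manifold $S$, and let $\Sigma_t$ be the completed universal cover of $(S,k_t)$. Suppose that*

*(i) $\left(\frac{1-t}{1-s}\right)^2k_s\le k_t\le k_s$ whenever $s\le t$;*

*(ii) $k_t\to0$ pointwise as $t\to1$;*

*(iii) each $\Sigma_t$ is uniformly locally CAT(1).*

*Then $\Sigma_{t_0}$ is CAT(1).*

The $\varepsilon$ in (iii) may depend on $t$. We need a version of Bowditch's theory of short loops [8] for spaces that are not locally compact.

**Lemma 3.2.** *Let $\Sigma$ be a complete, uniformly locally CAT(1) length space and let $l<2\pi$. There is a $\delta>0$ such that if two loops of length $\le l$ are uniformly within $\delta$ and one is majorized, then so is the other. A loop of length $\le l$ is majorized if and only if it can be contracted through loops of length $\le l$.*

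*Proof:* Let $f:D\to\Sigma$ majorize a loop $\gamma$ of length $\le l$. Choose two points bisecting the boundary curve of $D$, and let $o\in D$ be their midpoint. The distances from any boundary point to these two have sum $\le l/2$. By the spherical law of cosines, $D$ lies within $l/4<\pi/2$ of $o$. Contracting $D$ radially to $o$ therefore contracts $\gamma$ through loops of length $\le l$.

Take $\delta<\min(\varepsilon/2,\pi/2-l/4)$, and let $\gamma'$ have length $\le l$ and be uniformly within $\delta$ of $\gamma$. Apply theorem 2.2 at $x=f(o)$. By the lifting property, $B\to\Sigma$ is a local homeomorphism on the open $\pi/2$-ball about $\tilde x$. For each $s$, follow the image of the radial segment of $D$ from $x$ to $\gamma(s)$, and then the geodesic to $\gamma'(s)$. These paths have length $<\pi/2$ and vary continuously with $s$. So they lift, and the lifts vary continuously by the monodromy theorem. Their endpoints form a closed lift of $\gamma'$, of the same length. It is majorized by theorem 2.1, and hence so is $\gamma'$.

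It follows that majorization is preserved by homotopies through loops of length $\le l$. Since constant loops are majorized, the proof is complete. ∎

*Proof of theorem 3.1:* By (i) we may regard the $\Sigma_t$ as one space with a family of bilipschitz equivalent metrics. Fix $l\in(0,2\pi)$ and a smooth loop $\gamma$ in the universal cover of $S$, of $k_{t_0}$-length $\le l$. Its $k_t$-length is $\le l$ for all $t$. Choose a smooth contraction of $\gamma$. By (i), (ii) and Dini's theorem, all its loops have $k_t$-length $\le l$ when $t$ is near 1. So $\gamma$ is majorized in $\Sigma_t$ for such $t$.

Suppose $\gamma$ is majorized in $\Sigma_t$, and $s<t$ satisfies $l'=l(1-s)/(1-t)<2\pi$. Then $\gamma$ contracts through loops of length $\le l$ in $\Sigma_t$. These have length $\le l'$ in $\Sigma_s$, so $\gamma$ is majorized in $\Sigma_s$. After finitely many such steps we find that $\gamma$ is majorized in $\Sigma_{t_0}$. Any loop in $\Sigma_{t_0}$ of length $<l$ is a uniform limit of smooth loops like $\gamma$. By the lemma, every loop in $\Sigma_{t_0}$ of length $<2\pi$ is therefore majorized.

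If $d(x,y)<\pi$, choose paths from $x$ to $y$ with lengths tending to $d(x,y)$. Majorizing the loops formed by pairs of them shows that their midpoints form a Cauchy sequence. Thus midpoints exist, and by completeness so do geodesics. Finally, if $D$ majorizes a geodesic triangle, then the three corresponding arcs of its boundary are geodesics. So $D$ is the comparison triangle, and the CAT(1) inequality holds. ∎

## 4. Unitary holonomy

Call an irreducible Dunkl arrangement, with its weights, *unitary* if $\nabla^t$ has a nonzero parallel Hermitian form for all small $t>0$. Here we show that this is nearly always so.

**Theorem 4.1.** *Every irreducible Dunkl arrangement of dimension $n\ne2$ is unitary.*

*Remark:* For reflection arrangements with invariant weights, and for the braid arrangement with masses, this is proved in [13]. It can fail when $n=2$, by [7].

We will use Hirzebruch's inequality [16], much as Kelly did in [17]. Consider $s\geq4$ lines in $\mathbb CP^2$, no $s-1$ of them concurrent, and let $n_i$ be the number of points on exactly $i$ of them. The inequality implies $n_2+n_3\ge s$. In the two lemmas, $\mathcal H$ is an irreducible Dunkl arrangement, $n\ge3$, and $L$ ranges over the flats of codimension 2.

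**Lemma 4.2.** *Let $u_H\in H$ be given for each $H$. Suppose that for every $L$, the number of $H\supset L$ with $u_H\notin L$ is either $0$ or at least $4$. Then all $u_H$ vanish.*

*Proof:* Otherwise the number is at least 4 for some $L$, since the hyperplanes have intersection 0. By irreducibility there is a hyperplane $J\not\supset L$ whose normal is not orthogonal to $L^\perp$. Put $Y=L\cap J$, and view the hyperplanes containing $Y$ as lines in the plane $P(V/Y)$. Say that such a line $H$ is marked if $u_H\notin Y$, and call the point $[u_H]$ its mark. There are $s\ge4$ marked lines.

A point on exactly one, two or three marked lines is the mark of each of them. So the marked lines satisfy $2n_2+3n_3\le s$. By Hirzebruch's inequality, $s-1$ of them are concurrent. If the last missed their common point we would have $n_2=s-1$, which is too large. So they all pass through one point, which must be $L$.

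A line of the arrangement missing $L$ now meets each marked line at its mark. Hence $J$ is the only such line. For each $H\supset L$, the flat $H\cap J$ therefore lies in only two hyperplanes, and these are orthogonal. This contradicts the choice of $J$. ∎

**Lemma 4.3.** *Suppose $B_H\in\operatorname{End}(V)[[t]]$ satisfy $B_H(0)=R_H$, $B_H^2=a_HB_H$, $\sum B_H=1$, and the relations (2.1). Then a single element of $1+t\operatorname{End}(V)[[t]]$ conjugates every $B_H$ to $R_H$.*

*Proof:* Suppose $B_H=R_H+t^mN_H+\cdots$. Conjugation by $1+t^mX$ adds $[X,R_H]$ to $N_H$, and it suffices to make all $N_H$ vanish in this way. The quadratic equation gives $N_H=U_H+W_H$, where
$$U_H=(1-\pi_H)N_H\pi_H,\qquad W_H=\pi_HN_H(1-\pi_H).$$

Give $\operatorname{End}(V)$ the inner product $\langle A,B\rangle=\operatorname{tr}AB^*$. Conjugation changes $\sum U_H$ by $\sum a_H(1-\pi_H)X\pi_H$. As an operator on $X$ this is a positive combination of orthogonal projections, and its kernel consists of the $X$ preserving every normal line. Such an $X$ is scalar, because the plane spanned by two non-orthogonal normals contains a third. So the image consists of all traceless operators, and we may arrange that $\sum U_H=0$.

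Fix $L$, and let a bar denote compression to $L^\perp$. Put $\bar U_L=\sum_{H\supset L}\bar U_H$, and define $\bar W_L$ and $\bar N_L$ similarly. If $L$ lies in at least three hyperplanes, the $t^m$ term of (2.1) shows that $\bar N_L$ commutes with each $\bar R_H$. It is then scalar and traceless, so $\bar W_L=-\bar U_L$. If $L$ lies only in $H$ and $K$, the same term gives $a_K\bar W_H=-a_H\bar U_K$ and $a_H\bar W_K=-a_K\bar U_H$, and here $\bar U_H\perp\bar U_K$. In both cases $\langle\bar U_L,\bar W_L\rangle\le0$, with equality only if $\bar U_L=\bar W_L=0$.

For $H,K\supset L$ we have $\langle\bar U_H,\bar W_K\rangle=\langle U_H,W_K\rangle$, and this vanishes if $H=K$. Two distinct hyperplanes contain exactly one $L$, so
$$\sum_L\langle\bar U_L,\bar W_L\rangle=\Bigl\langle\sum_HU_H,\sum_KW_K\Bigr\rangle=0.$$
Thus every $\bar U_L$ and $\bar W_L$ vanishes.

Let $u_H\in H$ span the image of $U_H$. Then $\bar U_H$ is zero if $u_H\in L$, and otherwise is nilpotent with kernel $H\cap L^\perp$. Up to three nonzero nilpotent operators on a plane, with distinct kernels, are linearly independent. So lemma 4.2 applies and gives $U_H=0$. The same argument applies to the $W_H^*$. ∎

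*Proof of theorem 4.1:* For $n=1$ take $|z|^{-2t}|dz|^2$. Suppose $n\ge3$. We use Kohno's theorem [18]: holonomy identifies the completed group algebra of $\pi_1(M)$ with the completed algebra having one generator for each $H$, subject to the relations (2.1). Hence every representation $\pi_1(M)\to1+t\operatorname{End}(V)[[t]]$ is the holonomy of a formal connection $d-t\sum B_H\,d\ell_H/\ell_H$ whose coefficients satisfy (2.1). For such a connection, a meridian has holonomy conjugate to $\exp(2\pi i\,tB_H)$ within this group. The loop $e^{i\theta}z$ has holonomy $\exp(2\pi i\,t\sum B_H)$.

Let $\rho_t$ be the holonomy of $\nabla^t$ for real $t$, and apply this to the Taylor series of $(\rho_t^*)^{-1}$. Since $R_H$ is self-adjoint, $B_H$ is conjugate to $R_H$, and $\sum B_H=1$. By lemma 4.3, $\rho_t$ and $(\rho_t^*)^{-1}$ are formally conjugate. The linear equations for an intertwiner have analytic coefficients and a nonzero formal solution. So their maximal minors vanish identically, and they have a nonzero solution for each real $t$. This is an invariant sesquilinear form, and its Hermitian or skew-Hermitian part gives what we want. ∎

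## 5. The flat metrics

In this section $\mathcal H$ is irreducible and unitary. We first choose the parallel forms coherently. Invariance of a Hermitian form under the meridians is a linear system with coefficients analytic in $t\in\mathbb R$ and divisible by $t$. After division by $t$, the system at $t=0$ says that all $R_H$ are self-adjoint, and its solutions are the multiples of the inner product. So the solution space is a line for all $t$ outside a discrete set not containing 0. These lines extend to an analytic line bundle on $\mathbb R$. A nowhere vanishing section gives an analytic family of nonzero parallel forms $h_t$, with $h_0$ the given inner product.

For $t<1$ we put
$$g_t=\operatorname{Re}h_t,\qquad E=z/\beta,\qquad\varphi_t=h_t(E,E).$$
Since $\nabla^tE$ is the identity, $E$ is the position vector in suitable local flat coordinates. Thus $\partial\varphi_t=h_t(\cdot,E)$, the Levi form of $\varphi_t$ is $h_t$, and its $\nabla^t$-Hessian is $2g_t$. By (2.2), $\varphi_t(\lambda z)=|\lambda|^{2\beta}\varphi_t(z)$.

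**Theorem 5.1.** *(i) For $0\le t<1$ the form $h_t$ is positive-definite, and every tangent vector $v$ satisfies*
$$|h_t(C(v,v),z)|\le h_t(v,v).\tag{5.1}$$
*(ii) If $n\ge2$, then $h_1$ is positive-semidefinite with kernel $\mathbb Cz$. Also $\varphi_t=\alpha/\beta+\psi_t$, where $\alpha>0$ is a constant and $\psi$ extends analytically to $M\times[0,1]$ and continuously to $(V-0)\times[0,1]$.*

The assertions about definiteness go back to [13], and for fixed $t$ so does the local product structure in lemma 5.4; see also [6]. We give proofs because we need control of the dependence on $t$. We begin with (5.1), which is a statement about complex lines. The first lemma is a vector-valued relative of the definiteness of Thurston's area form [25].

**Lemma 5.2.** *Suppose $0<t<1$ and $h=h_t$ is positive-definite. Let $z,v\in M$ span a plane meeting the hyperplanes in distinct lines. Then, integrating with respect to area,*
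$$\limsup_{r\to\infty}\Bigl(\int_{|u|<r}h_{v+uz}(v,v)-\frac{\pi r^{2\beta}}\beta h_z(v,v)\Bigr)\le0.$$

*Proof:* On the trivial bundle with fiber $V$ over the line $v+uz$, the connection is $d-t\sum R_H\,du/(u-u_H)$, with distinct poles $u_H$. There is no resonance, so Frobenius' method gives the following parallel frames. Near $u_H$, with $s=u-u_H$ and $\mu=ta_H\in(0,1)$, there is a holomorphic frame $e_1,\dots,e_n$ for which $s^\mu e_1,e_2,\dots,e_n$ are parallel. Near $\infty$ there is a frame holomorphic in $1/u$ for which all $u^te_i$ are parallel. Since $h$ is invariant under monodromy, we may take these parallel frames orthonormal.

We seek a single-valued section $f$ with $\nabla_{\partial/\partial u}f=v$. Near each pole and near $\infty$, termwise integration in the parallel frame gives a single-valued holomorphic solution. Multiply these by cutoff functions and add them to get $f_0$. The error $v'=v-\nabla_{\partial/\partial u}f_0$ is smooth, with compact support away from the poles.

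For constant $e\in V$ and any section $f_1$ we have $\partial_uh(f_1,e)=h(\nabla_{\partial/\partial u}f_1,e)$. So we define $f_1$ by letting $h(f_1,e)$ be the convolution of $h(v',e)$ with $1/\pi\bar u$, and put $f=f_0+f_1$. The functions $h(f_1,e)$ are antiholomorphic near the poles and near $\infty$, and vanish at $\infty$.

In the parallel frame at $u_H$, the first component of $f$ has the form $s^{1-\mu}A(s)+\bar s^\mu B(\bar s)$ with $A,B$ convergent power series. The other components are smooth. So $f$ is bounded and $df=o(1/|s|)$. In the parallel frame at $\infty$,
$$f=\sum_{m\ge0}\bigl(A_mu^{\beta-m}+B_m\bar u^{-\beta-m}\bigr),\qquad A_m,B_m\in\mathbb C^n,$$
and (2.2) gives $\beta^2|A_0|^2=h_z(v,v)$. The mean of $|f|^2$ on a large circle $|u|=r$ is
$$2\operatorname{Re}\langle A_0,B_0\rangle+\sum_{m\ge0}\bigl(|A_m|^2r^{2\beta-2m}+|B_m|^2r^{-2\beta-2m}\bigr).$$

In any parallel orthonormal frame $\partial f$ is holomorphic. So $f$ is harmonic, and $\partial\bar\partial|f|^2=|\partial f|^2+|\bar\partial f|^2\ge h(v,v)$. Integrate this over $|u|<r$ using Green's formula. The poles contribute nothing, and the outer circle contributes $\pi\beta|A_0|^2r^{2\beta}+o(1)$. ∎

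**Lemma 5.3.** *If $0<t<1$ and $h=h_t$ is positive-definite, then (5.1) holds.*

*Proof:* For $n=1$ it is an equality. Otherwise, by continuity we may take $z,v$ as in lemma 5.2. For $w\in\mathbb C$ put
$$\varphi(w)=\varphi_t(z+wv),\qquad\rho(w)=h_{z+wv}(v,v).$$
Then
$$\partial^2\varphi(0)=h(\nabla_vv,E)=-\tfrac t\beta\,h(C(v,v),z),$$
so we must prove $|\partial^2\varphi|\le(t/\beta)\rho$.

Use frames like those above on this line. At a pole, $v\notin H$ and $E\in H$. Hence $\rho$ is comparable to $|s|^{-2\mu}$ nearby, and $\varphi$ is a smooth function plus $|s|^{2-2\mu}$ times another. So $\partial\bar\partial\varphi=\rho$ as distributions on $\mathbb C$. Near $\infty$, the functions $|w|^{2t}\rho$ and $|w|^{-2\beta}\varphi$ are smooth in $1/w$.

Consider the operator
$$\Lambda f(w)=\text{p.v.}\int\frac{f(w)-f(w')}{|w-w'|^{2+2\beta}},$$
where the integral is with respect to area in $w'$. It is a positive multiple of $(-\Delta)^\beta$, and has fundamental solution $c|w|^{-2t}$ with $c>0$ [19, chapter I]. Substituting $u=1/w'$ and using (2.2) gives
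$$\Lambda\rho(0)=\lim_{r\to\infty}\Bigl(\frac{\pi r^{2\beta}}\beta\rho(0)-\int_{|u|<r}h_{v+uz}(v,v)\Bigr)\ge0.$$
Replacing $z$ by $z+wv$ shows that $\Lambda\rho\ge0$ everywhere off the poles.

To deal with the poles, let $\chi_N$ be smooth, concave and nondecreasing, equal to the identity on $[0,N]$ and eventually constant. Then $\rho_N=\chi_N(\rho)$ is smooth. Off the poles, concavity gives $\Lambda\rho_N\ge\chi_N'(\rho)\Lambda\rho\ge0$. At the poles $\rho_N$ is maximal, so again $\Lambda\rho_N\ge0$. The behavior of $\rho$ at $\infty$ gives $\Lambda\rho_N=O(|w|^{-2})$. It follows that
$$\rho_N=c|w|^{-2t}*\Lambda\rho_N,$$
because the difference is killed by $\Lambda$ and tends to 0 at $\infty$, so it vanishes by the maximum principle.

Now define
$$Q_N=-\frac t\beta\Bigl(c\,\frac{\bar w}w\,|w|^{-2t}\Bigr)*\Lambda\rho_N.$$
Differentiating the kernels gives $\bar\partial Q_N=\partial\rho_N$. Since $\Lambda\rho_N\geq0$, we also have $|Q_N|\le(t/\beta)\rho_N\le(t/\beta)\rho$. Taking a weak-$*$ limit of a subsequence of the bounded functions $Q_N/\rho$, we obtain $Q$ with $\bar\partial Q=\partial\rho$ and $|Q|\le(t/\beta)\rho$. The distribution $\partial^2\varphi-Q$ is then an entire function tending to 0 at $\infty$. So $\partial^2\varphi=Q$, and the inequality at $w=0$ follows by continuity. ∎

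Next we describe the connections near a point $p\ne0$, using the decomposition at $p$. A dot will always denote the $t$-derivative at a fixed point $z$.

**Lemma 5.4.** *Near $p$ there are holomorphic coordinates $y=\Psi_t(z)=(y_0,\dots,y_k)\in V_0\oplus\dots\oplus V_k$, depending holomorphically on $t$ near $[0,1]$, with $y=z-p+O(|z-p|^2)$ and $\Psi_0(z)=z-p$, such that:*

*(i) each $H\ni p$ is given by $\ell_H(y)=0$, and $\nabla^t$ is the product of the trivial connection on $V_0$ and the Dunkl connections with parameters $t\lambda_j$ on the $V_j$;*

*(ii) in these coordinates the vector field $z$ is $p+\beta y_0+\beta\sum_{j\geq1} E_j$, where $E_j$ is the vector field $y_j/(1-t\lambda_j)$;*

*(iii) $\dot E_j=\lambda_j(1-t\lambda_j)^{-1}E_j+O(|y_j|^2)$.*

*Proof:* Put $x=z-p$. Write $C=C'+C''$, where $C'$ is the sum over the hyperplanes through $p$, and let $\nabla'=d-tC'$. Then $C'(x)=R$, and $R$ is $\nabla'$-parallel. A subscript $m$ will denote the homogeneous part of degree $m$ in $x$, where $dx$ has degree 1. The eigenvalues of $R$ lie in $[0,1)$. So for $m\ge1$ and $t$ near $[0,1]$, the operators $m-tR$ and $m-t\operatorname{ad}R$ have inverses of norm $O(1/m)$.

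First we find a holomorphic matrix $G$ with $G(p)=1$ carrying $\nabla^t$ to $\nabla'$. This means that the 1-form $D=dG-tC'G+tGC$ vanishes. The equation $D(x)=0$ is the recursion
$$(m-t\operatorname{ad}R)G_m=-t\,(GC''(x))_m,$$
whose solution converges, uniformly in $t$, by majorants. The form $D$ is the derivative of $G$ under a flat connection, so it is covariantly closed. Since $D(x)=0$, Cartan's formula shows that its lowest term $D_m$ is killed by $m-t\operatorname{ad}R$. It has no term of degree $\leq0$, so $D=0$.

Because $\nabla^t$ is torsion-free, $\theta=G\,dx$ is $\nabla'$-closed. Cartan's formula gives $\nabla'(\theta_m(x))=(m-tR)\theta_m$. So the vector field
$$e=G^{-1}\sum_{m\ge1}(1-tR)(m-tR)^{-1}\theta_m(x)=x+O(|x|^2)$$
satisfies $\nabla^te=G^{-1}(1-tR)G$. This is parallel, so the flow of $e$ preserves $\nabla^t$. It has no poles, so $e$ is tangent to each $H\ni p$. (For $t=0$ we simply have $e=x$.)

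By Poincaré's linearization theorem there are unique coordinates $y=x+O(|x|^2)$, holomorphic in $t$, in which $e$ is the radial field. In these coordinates each $H$ is a smooth hypersurface invariant under dilation, so it equals its tangent plane. The connection form is also invariant under dilation, so it equals its part of degree 0. This part is $-tC'$, which proves (i).

The two fields in (ii) have the same covariant derivative and the same value at $y=0$. The degree $m$ part of their difference is killed by $m-tR$, so they are equal.

For (iii), the field $y_j$ vanishes on $V_j^\perp$. Its derivative there is $-1/t\lambda_j$ times the sum of the residues of $\nabla^t$ along the hyperplanes of the $j$th factor. Residues are intrinsic, so in the original coordinates this derivative is the orthogonal projection to $V_j$, whatever $t$ is. Hence the $t$-derivative of the field $y_j$ vanishes to second order along $V_j^\perp$. ∎

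The form $h_t$ splits in the same way. For small $t>0$ it is positive-definite. Also, $V_j$ is then spanned by the images of the operators $T-1$, where $T$ is the holonomy of a meridian in the $j$th factor, and these $T$ act trivially on the other factors. So the factors are $h_t$-orthogonal. In particular each $V_j$ is unitary, with its own forms $h^j$ and functions $\varphi^j$. For small $t>0$, and hence by analyticity for all $t\in[0,1]$, we get
$$h_t=b_t\oplus c_1(t)h^1_{t\lambda_1}\oplus\dots\oplus c_k(t)h^k_{t\lambda_k}.\tag{5.2}$$
Here $b_t$ is a constant form on $V_0$, and $b_t$ and $c_j(t)$ are analytic in $t$. By lemma 5.4(ii),
$$\varphi_t=b_t(y_0+p/\beta,\;y_0+p/\beta)+\sum_jr_j^2,\qquad r_j^2=h_t(E_j,E_j)=c_j(t)\,\varphi^j_{t\lambda_j}(y_j).\tag{5.3}$$

*Proof of theorem 5.1:* (i) Suppose $h_t$ first degenerates at some $t<1$, with kernel the parallel subbundle $F$. By lemma 5.3 and continuity, (5.1) holds for this $t$. Applying it to $v+\varepsilon u$ with $v\in F$ and $\varepsilon\to0$ gives $h_t(C(u,v),z)=0$.

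Take $u$ and $v$ holomorphic and differentiate in an antiholomorphic direction. Since $\nabla^tz=\beta\ne0$, we get $C(u,v)\in F$. So $F$ is preserved by $d=\nabla^t+tC$, and is a constant subspace invariant under $C$. Taking residues, it is invariant under all $R_H$. This contradicts irreducibility, since $F\neq0,V$. So $h_t$ is positive-definite on $[0,1)$, and lemma 5.3 and continuity give (5.1).

By (5.3), homogeneity and induction on $n$, the function $\varphi$ extends continuously to $V\times[0,1)$ and is positive where $z\ne0$.

(ii) Clearly $h_1\ge0$. The holomorphic 1-form $h_1(\cdot,z)$ equals $b_1(dy_0,p)$ near $p$, so it extends to $V-0$, and to $V$ by Hartogs' theorem. It is invariant under dilation by (2.2), so it vanishes. Thus $z\in\ker h_1$, and $b_1(\cdot,p)=0$ at every $p$.

Call $H$ null if $\ker h_1$ contains the image of $T-1$, where $T$ is the holonomy of $\nabla^1$ around a meridian of $H$. This does not depend on the meridian, and $T\neq1$ because $0<a_H<1$. By (5.2), a hyperplane of the $j$th factor at $p$ is null just if $c_j(1)=0$.

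Choose $p$ spanning a flat of dimension 1. There $b_1=0$, so some $c_j(1)$ is nonzero. If $n=2$ this is the only factor. If $n\ge3$, two non-orthogonal hyperplanes belong to the same factor at any nonzero point of their intersection, so both or neither are null. By irreducibility none is null. In either case $\ker h_1$ has rank 1. It follows that at every $p$ we have $c_j(1)>0$ and $\ker b_1=\mathbb Cp$.

Write $b_t(p,p)=\alpha\beta+O(\beta^2)$. Since $b_t(\cdot,p)$ is divisible by $\beta$, (5.3) gives $\varphi_t=\alpha/\beta+\psi_t$ with $\psi$ as claimed. As $\alpha=\lim\beta\varphi_t$ is locally constant on $V-0$, it is a constant $\geq0$. Also $\partial\psi_t(z)=\beta\varphi_t$, so
$$\partial\psi_1(z)=\alpha.\tag{5.4}$$
If $\alpha=0$, then $\psi_1$ descends to a continuous function on $P(V)$. It is plurisubharmonic off the hyperplanes, hence everywhere, and so it is constant. This is impossible because its Levi form is $h_1\ne0$. ∎

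## 6. Branched covers over Dunkl arrangements

We can now prove the main result.

**Theorem 6.1.** *If $M$ is the complement of a Dunkl arrangement, with its Euclidean metric, then $\widehat M$ is CAT(0).*

*Remark:* For two or more lines through 0 in $\mathbb C^2$, Panov and Petrunin [23] proved that $\widehat M$ is CAT(0) if and only if every line through 0 makes an angle $\le\pi/4$ with one of them. They conjectured that in any dimension it suffices to impose this condition at the flats of codimension 2. Dunkl arrangements satisfy it, but we do not prove their conjecture for other arrangements.

In the three lemmas below, $\mathcal H$ is irreducible and unitary and $n\ge2$. For $0\le t<1$ the Levi-Civita connection of $g_t$ is $\nabla^t$, and $\operatorname{grad}\varphi_t=2E$. So $(M,g_t)$ is the Riemannian cone over
$$S_t=\{z\in M:\varphi_t(z)=1\}.$$
We will identify the $S_t$ using the time-dependent vector field
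$$Y=-\tfrac14\operatorname{grad}\dot\varphi-\frac E{2\beta}.$$
Differentiating $\varphi=\frac12d\varphi(E)$ gives $\dot\varphi=\frac12d\dot\varphi(E)+\varphi/\beta=-d\varphi(Y)$. So $\varphi$ is constant along trajectories.

Differentiating $g=\frac12\operatorname{Hess}\varphi$, and remembering that the connection depends on $t$, gives $\dot g=\frac12\operatorname{Hess}\dot\varphi+\frac12d\varphi(C)$. The Lie derivative is $\mathcal L_Yg=-\frac12\operatorname{Hess}\dot\varphi-g/\beta$. Therefore
$$(\dot g+\mathcal L_Yg)(u,v)=\frac1\beta\operatorname{Re}\bigl(h_t(C(u,v),z)-h_t(u,v)\bigr).\tag{6.1}$$
By (5.1) this lies between $-2g/\beta$ and 0.

The remaining difficulty is to keep the trajectories away from the hyperplanes. Our estimates take place in a small product of balls in the coordinates of lemma 5.4, and are uniform in $t\in[0,1)$. There $\beta\varphi$ is bounded above and away from 0, and $r_j^2$ is comparable to $|y_j|^{2-2t\lambda_j}$. Call a holomorphic vector field *logarithmic* if it is tangent to all the hyperplanes. The $t$-derivative of a family of logarithmic fields is logarithmic.

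**Lemma 6.2.** *A bounded family of logarithmic fields $\eta$ near $p\ne0$ satisfies $d\varphi_t(\eta)=O(1)$ on a smaller neighborhood. If $\eta=O(|y_j|^2)$ for some $j\geq1$, then $d\varphi_t(\eta)=O(r_j^2)$.*

*Proof:* We prove by simultaneous induction on dimension that, for $t$ in a compact subset of $[0,1)$, logarithmic fields on the unit ball of $V$ satisfy
$$|d\varphi_t(\eta)|\le K\varphi_t\sup|\eta|\qquad\text{for }|z|\le\tfrac12.\tag{6.2}$$
In dimension 1 this is immediate. In general, write $\eta=(\eta_0,\dots,\eta_k)$ near $p$. Apply (6.2), rescaled, to each factor in (5.3), and recall that $b_t(\cdot,p)/\beta$ is bounded. We get
$$|d\varphi_t(\eta)|\le K\Bigl(|\eta_0|+\sum_{i\geq1}r_i^2\sup_{y_i}|\eta_i|\Bigr),$$
where each supremum is taken with the other coordinates fixed. Since $|y_j|^2=O(r_j^2)$, both assertions follow.

By compactness, the first assertion gives (6.2) on the sphere $|z|=\frac12$. A logarithmic field on the ball vanishes at 0, so by the Schwarz lemma $|\eta(\lambda z)/\lambda|\le\sup|\eta|$ for $0<\lambda\le1$. Applying the estimate on the sphere to these rescaled fields gives (6.2) in full. ∎

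**Lemma 6.3.** *The field $Y$ descends to $P(M)=M/\mathbb C^*$, and each maximal trajectory in $P(M)$ stays in a compact set.*

*Proof:* We have $\dot\varphi(\lambda z)=|\lambda|^{2\beta}(\dot\varphi-\varphi\log|\lambda|^2)(z)$. So $Y$ is invariant under scalars of norm 1, and under all scalars modulo multiples of $z$. This proves the first claim.

Suppose a trajectory accumulates at a point $[p]$ of a hyperplane as $t$ tends to an endpoint $T\in[0,1]$ of its domain. Whenever it is near $[p]$, represent it by the point near $p$ with $y_0\perp p$ for the original inner product. The velocity of this representative is $Y$ plus a complex multiple of $z$. We claim that $y_0$ and the logarithms of the functions $q_j=r_j^2/\beta\varphi$ have bounded derivatives along it.

Complex multiples of $z$ annihilate $q_j$. From $r_j^2=\frac12d\varphi(E_j)$ and $\operatorname{grad}r_j^2=2E_j$ we get
$$(\partial_t+Y)\,r_j^2=\tfrac12d\varphi(\dot E_j)-r_j^2/\beta .$$
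So the derivative of $q_j$ is $d\varphi(\dot E_j)/2\beta\varphi$. This is $O(q_j)$ by lemmas 5.4(iii) and 6.2.

For $y_0$, regard $u\in V_0$ as a constant field in the $y$-coordinates, which is logarithmic. The function $d\varphi(u)=2\operatorname{Re}b_t(u,y_0+p/\beta)$ is analytic in $(z,t)$, even at $t=1$. So $d\dot\varphi(u)=O(1)-d\varphi(\dot u)=O(1)$.

With respect to $V_0=\mathbb Cp\oplus(V_0\cap p^\perp)$, the form $b_t$ has corner entry $\alpha\beta+O(\beta^2)$, off-diagonal entries $O(\beta)$, and a uniformly positive remaining block. Its inverse is therefore bounded, except for a corner entry $O(1/\beta)$. So the $V_0$-component of $\operatorname{grad}\dot\varphi$ is $O(1)+O(1/\beta)p$. The $V_0$-component of $z$ is $p+\beta y_0$. It follows that the derivative of $y_0$ is $O(1)+\sigma(p+\beta y_0)$ for some scalar $\sigma$. This derivative is orthogonal to $p$, so $\sigma=O(1)$. The claim is proved.

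The representative is close to $p$ exactly when $y_0$ and all $q_j$ are small. By the claim, once it comes close enough to $p$ at a time close enough to $T$, it stays in the chart until time $T$. But then each $q_j$ stays bounded away from 0, a contradiction. ∎

Since $\varphi$ is constant along trajectories in $M$, they exist for all $t\in[0,1)$. So the flow of $Y$ gives diffeomorphisms $\Phi_t:S_0\to S_t$. Let $k_t=\Phi_t^*g_t$.

**Lemma 6.4.** *The metrics $k_t$ satisfy conditions (i) and (ii) of theorem 3.1.*

*Proof:* We have $-2k_t/\beta\le\dot k_t\le0$ by (6.1) and (5.1), and this integrates to (i).

For (ii), the flow preserves the field $iz$, whose length on $S_t$ is $\beta$. With $u=iz$, the right side of (6.1) is $-2g(iz,v)/\beta$. So the flow also preserves the orthogonal complement of $iz$ in $TS_t$, which is $\{v:h_t(v,z)=0\}$. It remains to show that such a vector $v$ shrinks to 0 under the flow.

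The ratio $|h_t(C(v,v),z)|/h_t(v,v)$ is invariant under dilation. By lemma 6.3 we may evaluate it with $z$ in a fixed compact subset of $M$. The numerator is $\beta|\partial\psi_t(C(v,v))|=O(\beta|v|^2)$, where $|v|$ is the Euclidean norm. Since $\partial\psi_t(v)=0$, (5.4) shows that $v$ stays uniformly transverse to $\mathbb Cz=\ker h_1$. So the denominator is at least a positive constant times $|v|^2$.

Thus the ratio tends to 0. By (6.1), $\frac d{dt}\log k_t(v,v)\le-1/2\beta$ for $t$ near 1, and so $k_t(v,v)\to0$. ∎

*Proof of theorem 6.1:* We first prove by induction on $n$ that if $\mathcal H$ is irreducible and unitary, then the completed universal cover of $(M,g_t)$ is CAT(0) for every $t\in[0,1)$. Equivalently, $\widehat S_t$ is CAT(1). For $n=1$ we have $\widehat S_t=\mathbb R$. For $n\ge2$, by lemma 6.4 and theorem 3.1 it suffices to show that each $\widehat S_t$ is uniformly locally CAT(1).

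Fix $t$ and a point $p$ of the closure of $S_t$, which is a compact subset of $V-0$. Let $M'=V_0\times M_1\times\dots\times M_k$ be the complement of the hyperplanes through $p$, with the metric (5.2). Let $S'\subset M'$ be the set where (5.3) equals 1. By induction $\widehat{M'}$ is a product of CAT(0) spaces. It is the cone over $\widehat{S'}$, with vertex $(-p/\beta,0,\dots,0)$. So $\widehat{S'}$ is CAT(1).

For small $\delta$, let $U_\delta\subset M$ be the part of the chart where
$$b_t(y_0,y_0)+\sum r_j^2<\delta^2.\tag{6.3}$$
The map $\Psi_t:U_\delta\to M'$ is a Riemannian embedding preserving $\varphi$, and a homotopy equivalence. It is homotopic to the inclusion $U_\delta\subset M\subset M'$, through the $\Psi_s$ and translations along $p$. Hence $\pi_1(U_\delta)\to\pi_1(M)$ is injective, as in [2, lemma 5.4]. So each component of the preimage of $U_\delta$ in the universal cover of $M$ is a copy of its preimage in the universal cover of $M'$.

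The square root of the left side of (6.3) has gradient of norm at most 1. So in either $M$ or $M'$, a path of length $<\delta/2$ starting in $U_{\delta/2}$ stays in $U_\delta$. Therefore, for $x\in S_t\cap U_{\delta/2}$, the open $\delta/4$-balls about lifts of $x$ in $\widehat S_t$ and $\widehat{S'}$ are isometric. Finitely many sets $U_{\delta/2}$ cover $S_t$, and the lifts of their points are dense in $\widehat S_t$. So $\widehat S_t$ is uniformly locally CAT(1), completing the induction.

For a general Dunkl arrangement, $\widehat M=V_0\times\widehat M_1\times\dots\times\widehat M_k$, so we may assume irreducibility. If $n\ne2$, apply theorem 4.1 and the case $t=0$ of what we just proved. If $n=2$, then $\sum a_H=2$ and $\sum a_H|\pi_Hv|^2=1$ for every unit vector $v$. So $|\pi_Hv|^2\le\frac12$ for some $H$, and the theorem of Panov and Petrunin quoted above applies. ∎

## 7. Applications

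We now return to curved manifolds. The following theorem reduces to [2, theorem 5.1] when all the tangent arrangements consist of coordinate hyperplanes.

**Theorem 7.1.** *Let $X$ be a complete simply connected Riemannian manifold of sectional curvature $\le\kappa\le0$. Let $\Delta$ be the union of a locally finite family of complete connected totally geodesic submanifolds of codimension 2. Suppose that for each $x\in\Delta$ there is a linear isometry $T_xX\cong\mathbb R^m\times V$ under which the members through $x$ have tangent spaces $\mathbb R^m\times H$, with $H$ ranging over a Dunkl arrangement. Then $X-\Delta$ is aspherical, and the completion of its universal cover is CAT($\kappa$).*

**Corollary 7.2.** *Let $\Gamma$ be a discrete group of holomorphic isometries of a complete simply connected Kähler manifold $X$ of nonpositive sectional curvature. Let $\Delta$ be the union of the mirrors of the complex reflections in $\Gamma$. Then $X-\Delta$ is aspherical and its completed universal cover is CAT(0).*

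*Proof:* The mirrors are complete, connected and totally geodesic, and they are locally finite by discreteness. Those through $x$ are tangent to the mirrors of a finite unitary reflection group in $T_xX$. ∎

For $X=\mathbb C^n$ this proves the ramification conjecture [23, conjecture 1.1] for all groups preserving the complex structure. We do not treat the other groups in that conjecture.

**Corollary 7.3.** *The Deligne complex of every finitely generated Artin group is CAT(0) in the Moussong metric. The discriminant complement of every unimodal hypersurface singularity is aspherical. The moduli spaces of amply lattice-polarized K3 surfaces considered in [3] have contractible orbifold universal covers.*

*Proof:* Allcock [3, sections 7–8] deduces these statements from his conjecture 1.4, which is theorem 6.1 for finite Coxeter groups. ∎

The first statement is the conjecture of Charney and Davis [12]. By their work it gives another proof of the $K(\pi,1)$ conjecture.

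For theorem 7.1 we need one more fact. For reflection arrangements it is known, by work including that of Deligne [14] and Bessis [5], and for some of their restrictions it is proved in [4]. The argument here covers all restrictions and uses no classification.

**Lemma 7.4.** *The complement $M$ of a Dunkl arrangement is aspherical.*

*Proof:* We use induction on $n$, and may assume irreducibility. Any $\ell_H$ gives a splitting $M\cong\mathbb C^*\times P(M)$. So the case $n\le2$ is clear, and for $n\ge3$ it suffices to treat $P(M)$. By theorems 4.1 and 5.1 and equation (2.2), $h_1$ descends to a flat metric on $P(M)$. Let $N$ be the universal cover and $\widehat N$ its completion.

Near $[p]$ we use the slice $y_0\perp p$, on which the metric is the product (5.2) with $t=1$. Define $U_\delta$ in this slice by (6.3). As before, $\pi_1(U_\delta)$ injects into $\pi_1(M)$. It also injects into $\pi_1(P(M))$, as one sees from the splitting given by a hyperplane missing $p$.

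Every point of $\widehat N$ lies over some $[p]$, by compactness of $P(V)$. A small ball about it is therefore isometric to a ball about the vertex in the product of a Euclidean space and the $\widehat M_j$, taken with multiples of the metrics $h^j_{\lambda_j}$. This ball is CAT(0) by the proof of theorem 6.1. Its intersection with $N$ is the universal cover of $U_\delta$, which is contractible by induction.

Every loop in $\widehat N$ is uniformly close to a loop in $N$, hence homotopic to one. So $\widehat N$ is simply connected, and it is CAT(0) by the Cartan–Hadamard theorem [9, II.4.1]. Any map $f:S^i\to N$ thus extends to a map $F:D^{i+1}\to\widehat N$.

The compact image of $F$ has finite covers by arbitrarily small balls meeting $N$ in contractible sets. Triangulate $D^{i+1}$ finely, and send each interior vertex to a point of $N$ near its image under $F$. Using these covers and their Lebesgue numbers, extend over one skeleton at a time within $N$, keeping $f$ on the boundary. This shows that $f$ is null-homotopic in $N$. ∎

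*Proof of theorem 7.1:* We apply [3, theorem 1.3]. In our situation it gives both conclusions, provided that each $T_xX-T_x\Delta$ is aspherical and each tangent cone of the completed universal cover is CAT(0). The first condition is lemma 7.4.

It is also shown in [3] that a tangent cone at a point over $x$ is the completion of the cover of $T_xX-T_x\Delta$ determined by the local covering at $x$. Let $\Delta_x$ be the union of the submanifolds through $x$, and let $U$ be a small ball about $x$. The exponential map shows that the composite
$$U-\Delta\subset X-\Delta\subset X-\Delta_x$$
is a homotopy equivalence. So $\pi_1(U-\Delta)$ injects into $\pi_1(X-\Delta)$, and the local covering is universal. The tangent cone is therefore $\mathbb R^m\times\widehat M$, where $M$ is the complement of a Dunkl arrangement. It is CAT(0) by theorem 6.1. ∎
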